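# The mass and zeros of Saito–Kurokawa lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass of the Saito–Kurokawa lift of a Hecke eigenform becomes equidistributed on the Siegel modular threefold as the weight grows, and that the same is true of its zero divisor. Jääsaari, Lester and Saha obtained both statements under the Generalized Riemann Hypothesis. Our proof is unconditional.

**Mathematics Subject Classification.** 11F46, 11F37, 58J51.

## 1. Introduction and statement of results

Let $\mathbb H_2$ be the space of complex symmetric $2\times2$ matrices $Z=X+iY$ with $Y$ in the cone $\mathcal C$ of positive definite matrices. Put $\mathcal A_2=\mathrm{Sp}_4(\mathbb Z)\backslash\mathbb H_2$ and $d\mu=(\det Y)^{-3}dX\,dY$. A Siegel cusp form $F\neq0$ of weight $k$ defines a probability measure on $\mathcal A_2$,
$$d\mu_F=\|F\|^{-2}|F(Z)|^2(\det Y)^k\,d\mu .$$
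The holomorphic analogue of quantum unique ergodicity, considered in this setting by Cogdell and Luo [3], predicts that $\mu_F$ tends to $\mu/\mu(\mathcal A_2)$ along Hecke eigenforms of growing weight. In degree one this is known [11].

**Theorem A** (Holowinsky and Soundararajan). *As $f$ runs through Hecke eigencuspforms for $\mathrm{SL}_2(\mathbb Z)$ of weight $k\to\infty$, the probability measures proportional to $|f|^2y^{k-2}dx\,dy$ converge to $\frac3\pi y^{-2}dx\,dy$.*

By a theorem of Rudnick [19], the zeros of $f$ then equidistribute as well.

In degree two we consider Saito–Kurokawa lifts (see [5]). Let $k$ be even, put $\kappa=k-\frac12$, and let $f$ be a Hecke eigencuspform of weight $2k-2$ and level one. Let
$$g(z)=\sum_{D\ge1}c(D)D^{(\kappa-1)/2}e(Dz)$$
be the corresponding form of weight $\kappa$ in Kohnen's plus space. We take the $c(D)$ real and normalize by $\|g\|^2=\Gamma(\kappa)(4\pi)^{-\kappa}$. We identify half-integral symmetric matrices $T$ with integral binary quadratic forms, and so with points of $\mathbb Z^3$, and we write $D(T)=4\det T$. The lift of $f$ is
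$$F(Z)=\sum_{T>0}R(T)D(T)^{(\kappa-1)/2}e(\operatorname{tr}TZ),\qquad R(T)=\sum_{j\mid T}j^{1/2}\,c\Big(\frac{D(T)}{j^2}\Big).\tag{1.1}$$
The main result of [13] is the following.

**Theorem B** (Jääsaari, Lester and Saha). *Assume the Generalized Riemann Hypothesis. Then the mass and the zero divisors of the lifts $F$ equidistribute as $k\to\infty$.*

The hypothesis there concerns automorphic $L$-functions such as $L(s,f\otimes\chi)$. To our knowledge these are not covered by the recently announced proof of the Riemann Hypothesis for Dirichlet $L$-functions (see [21]), and we do not use that work. We remove the hypothesis.

**Theorem 1.** *Let $F$ run through the Saito–Kurokawa lifts of Hecke eigenforms, with $k\to\infty$. For every bounded continuous function $\varphi$ on $\mathcal A_2$,*
$$\int_{\mathcal A_2}\varphi\,d\mu_F\longrightarrow\frac1{\mu(\mathcal A_2)}\int_{\mathcal A_2}\varphi\,d\mu .$$
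*Moreover, as currents on $\mathbb H_2$,*
$$\frac1k[\operatorname{div}F]\longrightarrow-\frac{i}{2\pi}\partial\bar\partial\log\det Y .$$

We claim no rate of convergence, and the method does not apply to eigenforms that are not lifts. The main step is a bound for shifted convolution sums.

**Theorem 2.** *Fix a half-integral matrix $B$ with $\det B\ne0$ and a function $W\in C_c(\mathcal C)$. Then, uniformly in $f$,*
$$\sum_T R(T)R(T+B)W(T/k)=o(k^3).$$

In [13] such sums are bounded in absolute value, through fractional moments of central $L$-values. We find cancellation instead. The sum is a bilinear form in the numbers $c(D)$, whose kernel counts elements of given norm in a quadratic algebra. The cuspidal part of this kernel is small by a sieve bound, in the spirit of Holowinsky's half of [11]. The Eisenstein part is a sum over divisors, and the large sieve handles all but the largest of these. From the largest we extract a prime factor by Ramaré's identity, as in Matomäki and Radziwiłł [16]. This leads to centred divisibility matrices, a device familiar from Helfgott and Radziwiłł [8], and we bound their fourth moments by Duke's theorem.

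The shifts with $\det B=0$ need no asymptotic evaluation. Theorem 2 shows that every limit of the $\mu_F$ is singular, in the sense of the theory of singular automorphic forms (compare [12]), and this forces the limit to be uniform.

The letter $C$ denotes positive constants, not always the same. We write $\tau$ for the divisor function. If $-D$ is a discriminant, then $D=D_0r^2$ with $-D_0$ fundamental, and we put $r(D)=r$. The number $\eta\in(0,\frac1{10}]$ is a sufficiently small absolute constant. We also write
$$\mathscr L=\log\log k,\qquad P_1=\exp\big((\log k)^{1/4}\big),\qquad P_2=\exp\big((\log k)^{3/4}\big).$$
An integer is *rough* if it has no prime factor in $[P_1,P_2]$.

## 2. Basic lemmas

**Lemma 1.** *There is an absolute constant $\delta_0>0$ such that*

(a) $\sum_{D\le x}c(D)^2\ll x+k$;

(b) $c(D_0)^2\ll(kD_0)^{1/2-\delta_0}$ *and* $|c(D_0r^2)|\le\tau(r)^2|c(D_0)|$;

(c) $\sum_{r>k^\eta}\sum_{D_0\ll k^2/r^2}c(D_0)^2\ll k^{2-\eta}$.

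*Proof.* An orbit of $\Gamma_0(4)$ has $O(1+1/y_0)$ points in $[0,1]\times[y_0,\infty)$. Parseval's identity therefore gives
$$\sum_Dc(D)^2\,\Gamma(\kappa-1,4\pi Dy_0)\ll(1+1/y_0)\Gamma(\kappa),$$
and (a) follows with $y_0=k/(100x)$.

The Kohnen–Zagier formula [15] gives $c(D_0)^2\asymp L(\frac12,f\otimes\chi_{-D_0})/L(1,\mathrm{sym}^2f)$. So the first bound in (b) follows from subconvexity [18] and from [10]. The second follows from the Shimura relation and Deligne's bound.

In (c), the terms with $r\le k^{9/10}$ contribute $O(k^{2-\eta}+k^{19/10})$ by (a). The others have $D_0\ll k^{1/5}$ and contribute $O(k^{17/10})$ by (b). ∎

Let $\mathfrak M(\eta)$ be the set of $\theta\in\mathbb R/\mathbb Z$ lying within $k^{\eta-1}$ of a fraction with denominator at most $k^\eta$.

**Lemma 2.** *Fix $U\in C_c^\infty(0,\infty)$. For $k^2/\log k\le x\le k^2$,*
$$\int_{\mathfrak M(2\eta)}\Big|\sum_Dc(D)U(D/x)e(D\theta)\Big|^2d\theta\ll k^{2-\eta}.$$

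*Proof.* Put $s=(\kappa-1)/2$ and
$$\widetilde U(D)=\frac1{\Gamma(s)}\int_0^\infty U\Big(\frac s{2\pi xy}\Big)(2\pi Dy)^se^{-2\pi Dy}\frac{dy}y .$$
Then $\widetilde U(D)=U(D/x)+O(k^{-1/2})$, and $\widetilde U(D)\ll e^{-kD/(Cx)}$ for $D\ge Cx$. By Lemma 1(a) we may replace $U(D/x)$ by $\widetilde U(D)$ at a cost of $O(k)$. The sum is then an integral of $g(\theta+iy)$ over $y\asymp k/x$. By Cauchy–Schwarz and Stirling's formula, it remains to bound
$$\frac{k^{3/2}}{\|g\|^2}\int_{\mathfrak M(2\eta)}\int_{y\asymp k/x}|g(\theta+iy)|^2y^{\kappa-2}dy\,d\theta .\tag{2.1}$$

Write $g(z)=g_0(4z)+g_1(4z)$ according to the parity of $D$. The function $\Phi(u+iv)=(v/4)^\kappa(|g_0|^2+|g_1|^2)$ is invariant under $\mathrm{SL}_2(\mathbb Z)$ [5, §5], and $y^\kappa|g(z)|^2\le2\Phi(4z)$. For the arc about $a/q$, apply to $4z$ an element of $\mathrm{SL}_2(\mathbb Z)$ sending $4a/q$ to $\infty$. The image of the region of integration has $v\gg k^{1-8\eta}$, with $u$ in an interval of length $O(k)$. By Parseval's identity and Lemma 1(b),
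$$\frac1{\|g\|^2}\int_{v\gg k^{1-8\eta}}\int_0^1\Phi\,\frac{du\,dv}{v^2}\ll\frac1k\Big(1+\sum_{D\ll k^{8\eta}}c(D)^2\Big)\ll k^{-1/2-\delta_0+13\eta}.$$
There are at most $k^{4\eta}$ arcs, so (2.1) is $O(k^{2-\delta_0+17\eta})$. ∎

**Lemma 3.** *Let $|a_p|\le2$. For all but $O(k^{1/5})$ fundamental discriminants $\Delta_0$ with $|\Delta_0|\le k^3$,*
$$\sum_{p\le k}\frac{a_p\chi_{\Delta_0}(p)}p\ll\log\mathscr L .$$

*Proof.* We bound the primes up to $(\log k)^{300}$ trivially. For $(\log k)^{300}\le P\le k$, let $S_P$ be the part of the sum with $P<p\le2P$, and put $b=\lceil6\log k/\log P\rceil$. The large sieve for primitive characters gives $\sum_{\Delta_0}|S_P|^{2b}\ll(8b)^b$. Hence the number of $\Delta_0$ with $|S_P|>P^{-1/100}$ is $\ll P^{b/40}\le k^{7/40}$. Now sum over dyadic $P$. ∎

For $h\in C_c^\infty(\mathcal C)$ put $\mu_{F,B}(h)=\int h(Y)e(\operatorname{tr}BX)\,d\mu_F$, the integral being over $Y\in\mathcal C$ and $X$ modulo $1$.

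**Lemma 4.** *For compact $\Omega\subset\mathcal C$ we have $\sum_{T\in k\Omega}R(T)^2\ll k^3$. Moreover, there is $A_F\asymp k^{-3}$ such that, for fixed $B$ and $h$,*
$$\mu_{F,B}(h)=A_F\sum_TR(T)R(T+B)\,h\Big(\frac k{4\pi}T^{-1}\Big)+o(1).$$

*Proof.* Kohnen and Skoruppa [14] showed that
$$\|F\|^2\asymp\Gamma(k)\pi^{-k}\|g\|^2\asymp\Gamma(k)(4\pi)^{-k}\|\phi_1\|^2,\tag{2.2}$$
where $\phi_1,\phi_2,\dots$ are the Fourier–Jacobi coefficients of $F$. Let $Y_0$ be a random matrix in $\mathcal C$ with the Wishart density $I_k^{-1}(\det Y)^{k-3}e^{-4\pi\operatorname{tr}Y}$, where $I_k=\sqrt\pi\,\Gamma(k-\frac32)\Gamma(k-2)(4\pi)^{3-2k}$. Integrating over $X$, and writing $S=T+B/2$, we find that
$$\mu_{F,B}(h)=A_F\sum_TR(T)R(T+B)\Big(\frac{\det T\det(T+B)}{(\det S)^2}\Big)^{(\kappa-1)/2}\mathbb E\,h(S^{-1/2}Y_0S^{-1/2}).$$
Here $A_F=4^{\kappa-1}I_k/\|F\|^2\asymp k^{-3}$ by (2.2).

The power of the ratio of determinants is at most $1$, and it is $1+O(1/k)$ when $T/k$ lies in a compact subset of $\mathcal C$. The probability that $\|Y_0-\frac k{4\pi}I\|>u$ is $O(\exp(-\min(u^2/k,u)/C))$. So the expectation is $h(\frac k{4\pi}T^{-1})+O(k^{-1/2})$ for $T/k$ in a compact set. Outside a large enough compact set it is exponentially small in $k+\|T\|$, and those terms are negligible by Lemma 1(b).

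Since $\mu_{F,0}(h)\ll1$, the first claim follows on taking $B=0$ and $h\ge0$. The second then follows by Cauchy–Schwarz. ∎

We shall use Theorem 01 of Hall and Tenenbaum [7]. It says that if $G\ge0$ is multiplicative, $G(p)\le2$, and $\sum_p\sum_{i\ge2}G(p^i)p^{-i}\log p^i\le A$, then
$$\sum_{d\le x}G(d)\ll\frac{(1+A)x}{\log x}\sum_{d\le x}\frac{G(d)}d.\tag{2.3}$$

**Lemma 5.** *Define $R^*(T)$ as in (1.1), with $|c|$ in place of $c$. For compact $\Omega\subset\mathcal C$ and $1\le J\le\log k$,*
$$\sum_{T\in k\Omega,\ r(D(T))>J}R^*(T)^2\ll k^3\mathscr L^CJ^{-1/2}.$$

*Proof.* Suppose $D(T)=D_0r^2$ and $T$ has content $j$. Then $R^*(T)\le j^{1/2}\tau(r)^3|c(D_0)|$. Each class of forms has $O(1)$ members in $k\Omega$. By the class number formula, the number of such $T$ is therefore $O(kj^{-1}\tau(r)L(1,\chi_{-D_0}))$. So the sum is
$$\ll k\sum_{r>J}\tau(r)^8\sum_{D_0\ll k^2/r^2}L(1,\chi_{-D_0})\,c(D_0)^2 .$$
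The terms with $r>k^\eta$ are negligible by Lemma 1(c).

Applying (2.3) to $1*\chi_{-D_0}$ with $x=k^{20}$ gives $L(1,\chi_{-D_0})\ll\exp(\sum_{p\le k}\chi_{-D_0}(p)/p)$. By Lemma 3 this is $O(\mathscr L^C)$ apart from $O(k^{1/5})$ values of $D_0$, which are negligible by Lemma 1(b). Lemma 1(a) now completes the proof. ∎

Fix an integer $\ell\neq0$, and let $\rho_D(d)$ be the number of $m$ modulo $d$ with $d\mid m^2+\ell D$. Call $D$ *admissible* if $-D$ is a discriminant, $D\asymp k^2$ and $r(D)\le k^\eta$. For such $D$ the number $-\ell D$ is not a square. A statement holds for *almost all* $D$ if it holds for all but $O(k^{1/5+\eta})$ admissible $D$.

**Lemma 6.** *Let $D$ be admissible.*

(a) $\sum_{d\le k^2}\rho_D(d)/d\ll(\log k)^3$ *and* $\sum_{d\le k^2}\rho_D(d)^{9/8}/d\ll\exp(C(\log k)^{1/8})$.

(b) *For almost all $D$, the sum of $\rho_D(d)/d$ over rough $d$ with $k/P_1<d\ll k$ is $O((\log k)^{-1/5})$.*

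(c) *If $G$ is multiplicative and $0\le G\le\tau^2$, then*
$$\sum_{|m|\ll k}G(|m^2+\ell D|)\ll k\mathscr L^C\exp\Big(\sum_{p\le k}\frac{\rho_D(p)(G(p)-1)}p\Big).$$

*Proof.* For $p\nmid2\ell D$ we have $\rho_D(p^i)=1+(\frac{-\ell D}p)$. For all $p$ we have $\rho_D(p)\le 2$ and $\rho_D(p^i)\le4p^{\lfloor i/2\rfloor}$. Euler products give (a), since $\sum_{p\mid2\ell D}p^{-7/8}\ll(\log k)^{1/8}$.

By (2.3) and Lemma 3, for almost all $D$ each dyadic range in (b) contributes $O(\mathscr L^C\log P_1/\log P_2)$. There are $O(\log P_1)$ ranges, so the total is $O(\mathscr L^C(\log k)^{-1/4})$.

Part (c) is Henriot's form of the Nair–Tenenbaum bound [9], in which the factor depending on the discriminant is at most $\prod_{p\mid2\ell D}(1+1/p)^C$. ∎

The last lemma is Duke's theorem with congruence conditions.

**Lemma 7.** *There are absolute constants $C_0,\delta_1>0$ with the following property. Let $\Delta=\Delta_0r^2$ with $\Delta_0\ne1$ fundamental, and let $q$ be odd, squarefree and prime to $\Delta$. Let $\omega$ be a function on binary forms modulo $q$ with $|\omega|\le1$, and let $\langle\omega\rangle$ be its mean over the forms of discriminant $\Delta$ modulo $q$. Let $W_0$ be a smooth function supported in the ball of radius $\Lambda\ge1$ in $\mathbb R^3$, whose derivatives of order at most $C_0$ are bounded by $\Lambda$. Then*
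$$\sum_{\operatorname{disc}T=\Delta}\big(\omega(T)-\langle\omega\rangle\big)W_0\big(T/\sqrt{|\Delta|}\big)\ll(qr\Lambda)^{C_0}|\Delta|^{1/2-\delta_1}.$$

*Proof.* Let $\mathbf G=\mathrm{PGL}_2$ act on forms as the special orthogonal group of the discriminant. Let $\mathbf H$ be the stabilizer of the principal form $T_0$ of discriminant $\Delta_0$. Let $g_\infty\in\mathbf G(\mathbb R)$ carry a fixed form of discriminant $\pm1$ to $T_0/\sqrt{|\Delta_0|}$. Normalize the Haar measure of $\mathbf H(\mathbb A)$ by a fixed choice at infinity and by giving $\mathbf H(\mathbb A_{\rm fin})\cap\mathbf G(\widehat{\mathbb Z})$ volume one.

We quote Duke's theorem [4] in its quantitative adelic form (see [2], [6], [17]). If $\Theta$ is smooth and compactly supported on $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$, and is orthogonal to $1$ and $\chi_{\Delta_0}\circ\det$, then
$$\int_{\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A)}\Theta(hg_\infty)\,dh\ll|\Delta_0|^{1/2-\delta_1}\mathcal S(\Theta).\tag{2.4}$$
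Here $\mathcal S$ is a fixed Sobolev norm as in [18, §2]. It grows polynomially with the level, the derivatives and the height of the support. (The periods in the spectral expansion are given by the formulas of Waldspurger and Hecke. The saving is subconvexity for quadratic twists, with polynomial dependence on the representation [18].)

The group $\mathbf G(\mathbb Z_p)$ is transitive on the $p$-integral forms of discriminant $\Delta_0$. Hence the weight that our sum gives to the adelic form $r\,gT_0$ can be written as $\int_{\mathbf H(\mathbb A)}\Phi(ghg_\infty)\,dh$, where $\Phi_p$ is the indicator of $\mathbf G(\mathbb Z_p)$ for $p\nmid qr$. The level, support and derivatives of $\Phi$ are polynomially bounded in $qr\Lambda$. As $\mathbf G(\mathbb Q)$ is transitive on the rational forms of discriminant $\Delta_0$, our sum is the period (2.4) of $\Theta(g)=\sum_{\gamma\in\mathbf G(\mathbb Q)}\Phi(\gamma g)$. The factor of $\Phi$ at $q$ has mean zero, and $\chi_{\Delta_0}$ is unramified at $q$. So $\Theta$ has the required orthogonality. ∎

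## 3. Lemmas on bilinear forms

Fix $V\in C_c^\infty(\mathbb R)$. Let $\alpha$ and $\beta$ be sequences supported on admissible integers, put $\widehat\alpha(\theta)=\sum_D\alpha(D)e(D\theta)$, and suppose that
$$\sum|\alpha(D)|^2\ll k^2,\qquad\sum|\beta(D)|^2\ll k^2,\qquad\int_{\mathfrak M(\eta)}|\widehat\alpha|^2\ll k^{2-\eta/2}.\tag{3.1}$$
Given integers $D$ and $m$, we always write
$$D'=D+2m-\ell,\qquad n=m^2+\ell D=(m-\ell)^2+\ell D'.\tag{3.2}$$
Define
$$A_d=\sum_{D,m:\ d\mid n}\alpha(D)\beta(D')V(m/k).$$
By (3.2), for $d\ll k$ we have the trivial bound
$$\sum_{D,\ |m|\ll k,\ d\mid n}|\alpha(D)\beta(D')|\ll\frac kd\sum_D\big(|\alpha(D)|^2+|\beta(D)|^2\big)\rho_D(d).\tag{3.3}$$
The next two lemmas improve on it.

**Lemma 8.** *We have $\sum_{d\ll k/P_1}|A_d|\ll k^3P_1^{-1/200}$.*

**Lemma 9.** *Let $\chi$ be completely multiplicative with $|\chi|\le1$. Let $h$ be a function on $(0,\infty)$ that vanishes beyond a fixed point and satisfies $|(z\frac d{dz})^ih(z)|\le1$ for $0\le i\le2$. Then*
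$${\sum_d}'\chi(d)h(d/k)A_d\ll k^3P_1^{-1/300},$$
*where the dash excludes the rough $d>k/P_1$.*

### 3.1. Proof of Lemma 8

Put $H=kP_1^{-1/2}$, and let $\alpha_d(D)$ be the mean of $\alpha(D+2dt)$ over $1\le t\le H/d$. The substitution $(D,m)\mapsto(D+2dt,m-dt)$ fixes $D'$ and the class of $n$ modulo $d$. It changes $V(m/k)$ by $O(H/k)$. By (3.3) and Lemma 6(a), replacing $\alpha$ by $\alpha_d$ in every $A_d$ therefore costs $O(k^3P_1^{-1/3})$ in total. After this replacement, Cauchy–Schwarz bounds the sum by $k^2(\log k)^2E^{1/2}$, where
$$E=\sum_{d\ll k/P_1}\frac1d\sum_D\rho_D(d)|\alpha_d(D)|^2 .$$

First take the terms with $\rho_D(d)>P_1^{1/8}$. Since $\rho_D(d)$ has period $d$ in $D$, convexity allows us to replace $\alpha_d$ by $\alpha$ in them. By the second bound in Lemma 6(a), they contribute $O(k^2P_1^{-1/65})$.

By Parseval's identity the other terms contribute at most $P_1^{1/8}\int_0^1|\widehat\alpha|^2G$, where
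$$G(\theta)\ll\sum_{d\ll k/P_1}\frac1d\min\Big(1,\frac d{H\|2d\theta\|}\Big)^2 .$$
We always have $G\ll\log k$, so by (3.1) the set $\mathfrak M(\eta)$ is negligible.

Let $\theta\notin\mathfrak M(\eta)$. The minimum is $O(P_1^{-1/4})$ unless $\theta$ is within $P_1^{3/4}/k$ of a reduced fraction $a/q$ with $q\mid2d$. In that case $q>k^\eta$. There are $O(1+x^2P_1^{3/4}/k)$ such fractions with $x<q\le2x$, and each contributes $O(x^{-1}\log k)$ to $G$. Summing over dyadic $x$ with $k^\eta\ll x\ll k/P_1$, we obtain $G(\theta)\ll P_1^{-1/4}\log k$.

Thus $E\ll k^2P_1^{-1/65}$, and the lemma follows. ∎

### 3.2. Proof of Lemma 9

**Extracting a prime.** In this proof $p$ denotes a prime in $[P_1,P_2]$, and $\nu(d)$ is the number of such primes dividing $d$. Lemma 8 covers the rough $d\le k/P_1$. The expression
$$\sum_{pd_1=d}\frac1{1+\nu(d_1)}$$
is at most $1$. It vanishes for rough $d$, and it equals $1$ for all other $d$ not divisible by any $p^2$. By (3.3), the $d$ divisible by some $p^2$ contribute $O(k^3(\log k)^C/P_1)$. It therefore suffices to bound
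$$\sum_d\Big|\sum_p\chi(p)h(pd/k)A_{pd}\Big|.$$

Here $d\ll k/P_1$. By Lemma 8 we may discard the $d\le k/P_2^2$, and we may then replace $A_{pd}$ by $A_{pd}-A_d/p$. Split into ranges $P<p\le2P$ and $k/(2H)<d\le k/H$, where $H$ is an integer with $P\ll H\ll P_2^2$. In each range separate $p$ from $d$ in $h(pd/k)$ by Mellin inversion. It is now enough to prove, for arbitrary $|y_p|\le1$, that
$$\Sigma:=\sum_{d\asymp k/H}\Big|\sum_{D,m:\ d\mid n}\alpha(D)\beta(D')V(m/k)\,\vartheta(n/d)\Big|\ll k^3(\log k)^CP^{-1/4},\tag{3.4}$$
where $\vartheta(x)=\sum_{P<p\le2P}y_p(1_{p\mid x}-1/p)$.

**Reduction to small matrices.** Average the inner sum over the substitutions
$$(D,m)\mapsto\big(D+2du,\ m+d(t-u)\big),\qquad1\le u,t\le H.$$
They send $D'$ to $D'+2dt$ and preserve the condition $d\mid n$. To a triple $(D,d,m)$ with $d\mid n$ attach the binary form
$$T(x,y)=dx^2+2mxy+(n/d)y^2,$$
which has discriminant $-4\ell D$. The substitution sends $n/d$ to $T(t-u,1)+2\ell u$. Let $M(D,d,m)$ be the matrix with entries $\vartheta\big(T(t-u,1)+2\ell u\big)$ for $1\le u,t\le H$. Let $M^*(D,d,m)$ be the matrix given by the same formula for $|u|,|t|\le H$.

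Fourier inversion separates $u$ from $t$ in $V$. Writing $\|\cdot\|$ for the operator norm, we obtain
$$\Sigma\ll H^{-2}\sum_{D,d,m}\|M(D,d,m)\|\Big(\sum_u|\alpha(D+2du)|^2\Big)^{1/2}\Big(\sum_t|\beta(D'+2dt)|^2\Big)^{1/2},$$
where $d\asymp k/H$, $|m|\ll k$ and $d\mid n$. For $1\le u\le H$, the matrix $M(D,d,m)$ is a submatrix of $M^*(D+2du,d,m-du)$. Hence Cauchy–Schwarz, (3.2) and Lemma 6(a) give
$$\Sigma^2\ll\frac{k^3(\log k)^3}{H^2}\sum_D|\alpha(D)|^2\sum_{d,m}\|M^*(D,d,m)\|^2 .$$
So (3.4) will follow once we show, for each admissible $D$, that
$$\sum_{d,m}\|M^*(D,d,m)\|^2\ll k(\log k)^CH^2P^{-1/2}.\tag{3.5}$$

**The fourth moment.** There are $O(k(\log k)^3)$ pairs $(d,m)$. A single prime $p$ contributes to $M^*$ a matrix of Hilbert–Schmidt norm $O(HP^{-1/2})$, since for fixed $t-u$ divisibility by $p$ determines $u$ modulo $p$. We may therefore remove from $\vartheta$ the $O(\log k)$ primes dividing $D$.

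Majorize the range of $T$ by a smooth weight $W_0(T/\sqrt{4|\ell|D})$ with $0\le W_0\le 1$, supported where $d\asymp k/H$ and $|m|\ll k$. We can choose it to satisfy the conditions of Lemma 7 with $\Lambda\ll H^C$. Use $\|M^*\|^4\le\operatorname{tr}\big((M^*\,{}^t\overline{M^*})^2\big)$ and expand. The weighted sum of $\|M^*\|^4$ is at most
$$\sum_{u_1,u_2,t_1,t_2}\ \sum_{p_{11},p_{12},p_{21},p_{22}}\Big|\sum_TW_0\,\omega(T)\Big|,\qquad\omega(T)=\prod_{i,j}\Big(1_{p_{ij}\mid T(s_{ij},1)+2\ell u_i}-\frac1{p_{ij}}\Big),$$
where $s_{ij}=t_j-u_i$. We have $P,H\le k^{o(1)}$ and $r(D)\le k^\eta$. So Lemma 7 lets us replace $\omega$ by $\langle\omega\rangle$ with a total error $O(k^{1-\delta_1})$.

The mean $\langle\omega\rangle$ is a product of local means over the distinct primes among the $p_{ij}$. Modulo such a prime $p$ there are $p^2\pm p$ forms of discriminant $-4\ell D$. Among them:

- exactly $p$ take a given nonzero value at $(s,1)$;
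- at most $2p$ vanish at $(s,1)$;
- at most two take given values at both $(s,1)$ and $(s',1)$, if $s\not\equiv s'$.

Indeed, after a change of basis these values are the outer coefficients of the form. It follows that every local mean is $O(1/p)$. It also follows that the local mean at $p=p_{11}$ is $O(1/p^2)$, whether or not this prime is repeated, unless $p\mid u_1$ or $s_{11}$ is congruent to another $s_{ij}$ modulo $p$. For given $p$, these exceptions make up a proportion $O(1/P)$ of the tuples $(u_1,u_2,t_1,t_2)$.

Summing over the primes and the tuples, we conclude that
$$\sum_{d,m}\|M^*\|^4\ll k(\log k)^3H^4/P.$$
Cauchy–Schwarz now gives (3.5). ∎

## 4. Proof of Theorem 2

### 4.1. Reduction to Hecke characters

Put $\ell=-D(B)\neq0$. Define an integral linear form $m=m(T)$ by $D(T+B)=D(T)+2m-\ell$, so that the notation (3.2) applies with $D=D(T)$. The ternary quadratic form $n=m^2+\ell D$ has radical $\mathbb QB$. Hence there are a quadratic étale algebra $K$, with maximal order $\mathcal O$ and norm $N$, an integer $s_0\ne0$, and a linear map $\xi:\mathbb Z^3\to\mathcal O$, such that $N\xi=s_0n$. The map $T\mapsto(m,\xi)$ identifies $\mathbb Z^3$ with a subgroup of finite index in $\mathbb Z\times\mathcal O$.

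Let $J=(\log k)^{\epsilon}$, with $\epsilon>0$ small and fixed. The set $n=0$ in $\mathcal C$ is a cone over a null subset of the hyperbolic plane. Also $R(T)$ depends only on the content and the discriminant of $T$. For $r(D(T))\le J$ we use the equidistribution of Heegner points ([4], and [1] for general discriminants), and for the other $T$ we use Lemma 5. With Lemma 4, these show that $\limsup k^{-3}\sum R(T)^2$, taken over $T/k\in\operatorname{supp}W$ in a neighbourhood of this cone, tends to $0$ as the neighbourhood shrinks.

By Cauchy–Schwarz, Lemma 4 and uniform approximation, we may therefore assume that
$$W(T/k)=V(m/k)\,w(\xi/k),$$
where $V$ and $w$ are smooth with small supports, and $N\xi$ has a fixed nonzero sign on the support of $w$. Choose $U\in C_c^\infty(0,\infty)$ with $U(D/k^2)=1$ whenever $W(T/k)\ne0$. As the supports are small, we can arrange that $s_0(y^2+\ell x)$ has this same sign on $\operatorname{supp}U\times\operatorname{supp}V$.

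By Lemma 5 we may restrict (1.1) to $j\le J$ and $r(D(T))\le k^\eta$, in both $R(T)$ and $R(T+B)$. It is then enough to prove, for $j,j'\le J$, that
$$\sum_{D,m}\alpha(D)\beta(D')V(m/k)\sum_{\xi\in\mathcal O,\ N\xi=s_0n}\omega(m,\xi)w(\xi/k)\ll J^Ck^3(\log k)^{-1/5}.\tag{4.1}$$
Here $\alpha(D)=c(D/j^2)U(D/k^2)$ and $\beta(D)=c(D/j'^2)$, both restricted to admissible $D$. The function $\omega$ is the indicator of the conditions $T\in\mathbb Z^3$, $j\mid T$ and $j'\mid T+B$. It has a period $Q\ll J^2$, which we take divisible by $8s_0\operatorname{disc}K$.

Write $|n|=n_0n_1$ with $n_0\mid Q^\infty$ and $(n_1,Q)=1$. Then $(\xi)=\mathfrak{da}$, where the ideals $\mathfrak d$ and $\mathfrak a$ have norms $|s_0|n_0$ and $n_1$. Fix $\mathfrak d$, and fix $m$ modulo $Q$. Consider the function $w(x_\infty/k)\omega(m,x_{\rm fin})$ on the ideles $x$ of $K$ whose finite part generates $\mathfrak d$, extended by zero. Summing it over $K^\times$ gives a smooth, compactly supported function on the idele class group. Its value at the class of $\mathfrak a^{-1}$ is the contribution of the $\xi$ generating $\mathfrak{da}$. We apply Fourier inversion and then sum over $\mathfrak d$ and $\mathfrak a$. This gives
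$$\sum_{N\xi=s_0n}\omega(m,\xi)w(\xi/k)=\int b_\psi(m,n_0)\lambda_\psi(n_1)\,d\psi,\qquad\lambda_\psi(n_1)=\sum_{N\mathfrak a=n_1}\psi(\mathfrak a).$$

The integral is over the unitary Hecke characters of $K$ of conductor dividing $Q$. Let $|\psi|$ denote $2$ plus the size of the archimedean parameters. The characters with $|\psi|\le x$ have measure $O(Q^2x^2)$. The coefficient $b_\psi$ has period $Q$ in $m$, and $b_\psi\ll_A\tau(n_0)|\psi|^{-A}$ for every $A$.

It therefore suffices to show, for each $\psi$ and each function $b$ of period $Q$ in $m$ with $|b(m,n_0)|\le\tau(n_0)$, that
$$\sum_{D,m}\alpha(D)\beta(D')V(m/k)\,b(m,n_0)\lambda_\psi(n_1)\ll(Q|\psi|)^Ck^3(\log k)^{-1/5}.\tag{4.2}$$

### 4.2. Terms bounded in absolute value

Call a function $\mathcal K(n)\ge0$ *thin* if $\sum_{|m|\ll k}\mathcal K(m^2+\ell D)$ is at most $k^{1+o(1)}$ for all admissible $D$, and is $O\big((Q|\psi|)^Ck(\log k)^{-1/5}\big)$ for almost all $D$. Any part of $b\lambda_\psi$ bounded by a thin function makes an acceptable contribution to (4.2). To see this, use $2|\alpha\beta|\le|\alpha|^2+|\beta|^2$, the symmetry (3.2) and Lemma 1(a). By Lemma 1(b), the exceptional $D$ contribute at most $k^{1/5+\eta+3/2+1+o(1)}$.

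By Lemma 6(c), the function $\tau(n)$ is thin if $|\psi|>\log k$. So we assume that $|\psi|\le\log k$.

**Case 1: $K$ is a field and $\psi$ differs from its Galois conjugate $\psi^\sigma$.** Put $\psi'=\psi/\psi^\sigma$. For inert $p$ we have $\lambda_\psi(p)=0$. For split $p=N\mathfrak p$,
$$|\lambda_\psi(p)|\le\frac{|\lambda_\psi(p)|^2+2}{2\sqrt2}=\sqrt2+\frac{\operatorname{Re}\psi'(\mathfrak p)}{\sqrt2}.$$
The character $\psi'$ is nontrivial, and it is trivial on the ideles of $\mathbb Q$. So $L(s,\psi')$ is entire, and $L(1+1/\log k,\psi')\ll(Q|\psi|)^C$. Hence
$$\sum_{p\le k,\ p\nmid Q}\frac{|\lambda_\psi(p)|-1}p\le-\Big(1-\frac1{\sqrt2}\Big)\mathscr L+C\log(Q|\psi|).$$
Apply Lemma 6(c) with $G(|n|)=\tau(n_0)|\lambda_\psi(n_1)|$, and Lemma 3 with $a_p=G(p)-1$. Since $1-1/\sqrt2>1/5$, the function $G$ is thin. This proves (4.2) in Case 1.

**Case 2: $K=\mathbb Q\times\mathbb Q$, or $\psi=\psi^\sigma$.** Now $\lambda_\psi=\chi_1*\chi_2$, where $\chi_a(d)$ is the product of a Dirichlet character modulo $Q^2$ and a factor $d^{it_a}$ with $t_a\ll|\psi|$. Fix a smooth function $h_0\geq 0$ on $(0,\infty)$ with $h_0(x)+h_0(1/x)=1$ and $h_0(x)=0$ for $x\ge2$. Then $\lambda_\psi(n_1)$ is the sum of
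$$\chi_2(n_1)\sum_{d\mid n}\chi_1\overline{\chi_2}(d)\,h_0(d/\sqrt{n_1})\tag{4.3}$$
and the same expression with $\chi_1$ and $\chi_2$ exchanged. It suffices to treat (4.3). We remove two kinds of terms from it.

First consider the rough $d>k/P_1$. We have $\tau(n_0)\le2\#\{d_0\mid n_0:d_0\le\sqrt{n_0}\}$. The products $dd_0$ are distinct rough divisors of $n$ lying in $(k/P_1,Ck]$. By Lemma 6(b), the number of such divisors is a thin function.

Next consider the $n$ with $n_0>x:=(\log k)^{100}$. Such an $n$ has a divisor $d_0\mid Q^\infty$ with $x<d_0\le Qx$. Since $\rho_D(d_0)\le Q^Cd_0^{1/2}$, this happens for $O(Q^Ckx^{-1/4})$ values of $m$. By Cauchy–Schwarz and Lemma 6(c) with $G=\tau^2$, the function $\tau(n)1_{n_0>x}$ is thin.

### 4.3. Completion of the proof of Theorem 2

It remains to bound the contribution of (4.3) for each fixed $n_0\le(\log k)^{100}$, with the rough $d>k/P_1$ omitted. Consider the condition that $n_0$ has the given value, the coefficient $b(m,n_0)$, and the Dirichlet character in $\chi_2(n_1)$. All three have period $n_0Q^2$ in $D$ and $m$. We expand their product in additive characters.

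The factor $n_1^{it_2}h_0(d/\sqrt{n_1})$ is a smooth function of $D/k^2$, $m/k$ and $d/k$. We multiply it by a cutoff equal to $1$ on $\operatorname{supp}U\times\operatorname{supp}V$, and expand it in a Fourier series in the first two variables. Frequencies above $k^{\eta/2}$ are negligible. The coefficients are functions of $d/k$ of the kind allowed in Lemma 9, multiplied by constants of total size $O(|\psi|^C)$.

Since $m=(D'-D+\ell)/2$, all these exponentials can be absorbed into $\alpha$ and $\beta$. We are left with a linear combination, of total weight $O((\log k)^C)$, of sums as in Lemma 9. In each of them $\alpha(D)$ has been multiplied by some $e(\theta_0D)$, where $\theta_0$ is within $O(k^{\eta/2-1})$ of a fraction with denominator $O((\log k)^C)$.

We check (3.1). The first two bounds follow from Lemma 1(a). The map $\theta\mapsto j^2(\theta+\theta_0)$ preserves measure and sends $\mathfrak M(\eta)$ into $\mathfrak M(2\eta)$. So Lemma 2 gives the third bound when the restriction $r(D)\le k^\eta$ is dropped. By Lemma 1(b) and (c), this restriction changes $\alpha$ by a sequence whose squared norm is $O(k^{2-\eta/2})$.

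Lemma 9 now bounds the remaining terms by $k^3(\log k)^CP_1^{-1/300}$. This proves (4.2), and with it Theorem 2. ∎

## 5. Proof of Theorem 1

### 5.1. The mass near the boundary

Kohnen and Skoruppa [14] showed that $\|\phi_m\|^2=\|\phi_1\|^2m^{k-1}b(m)$, where
$$\sum_{m\ge1}\frac{b(m)}{m^s}=\frac{\zeta(s)\zeta(s+1)L(s+\frac12,f)}{\zeta(2s+2)}.$$
By Deligne's bound, $\sum_{m\le x}b(m)\ll x$ uniformly in $f$.

Put $t=\det Y/y_{11}$. The part of Siegel's fundamental domain with $t\le t_0$ is relatively compact. The rest lies in the part $t>t_0$ of a fundamental domain for the Jacobi group. By Parseval's identity and (2.2), for fixed $t_0$ and large $k$ its mass is
$$\ll\frac1{\|F\|^2}\sum_m\|\phi_m\|^2\int_{t_0}^\infty t^{k-3}e^{-4\pi mt}dt\ll\frac1{k^2}\sum_mm\,b(m)\frac{\Gamma(k-2,4\pi mt_0)}{\Gamma(k-2)}\ll t_0^{-2}.$$
So no mass escapes to the boundary, and every sequence of the $\mu_F$ with $k\to\infty$ has a subsequence converging weakly to a probability measure.

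### 5.2. The limit measure

Lift such a limit to $\mathbb H_2$ and write it as $u\,d\mu$. Here $u\ge0$ is a distribution invariant under $\mathrm{Sp}_4(\mathbb Z)$. By Lemma 4 and Theorem 2, its Fourier coefficients in $X$ vanish at every $B$ with $\det B\ne0$. Equivalently,
$$\mathcal Du=0,\qquad\mathcal D=\frac{\partial^2}{\partial x_{11}\partial x_{22}}-\frac14\frac{\partial^2}{\partial x_{12}^2}.$$

The operator $\mathcal D$ comes from the enveloping algebra of $\mathrm{Sp}_4(\mathbb R)$. Hence its conjugates $\gamma\mathcal D\gamma^{-1}$ span a finite-dimensional space and depend polynomially on $\gamma$. They annihilate $u$ when $\gamma\in\mathrm{Sp}_4(\mathbb Z)$. By Zariski density they do so for all $\gamma\in\mathrm{Sp}_4(\mathbb R)$.

Let $\mathcal D_0$ be the mean of these conjugates over the stabilizer of $iI$. For $Z=\gamma(iI)$ put $\mathcal D_Z=\gamma\mathcal D_0\gamma^{-1}$, and define $(\mathcal E\varphi)(Z)=(\mathcal D_Z\varphi)(Z)$. Then $\mathcal E$ is a finite combination of conjugates of $\mathcal D$ with smooth coefficients, so $\mathcal Eu=0$. It is an invariant operator of order at most two that annihilates constants. It is therefore a multiple of the Laplacian.

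This multiple is not zero. At $iI$ the principal symbol of $\mathcal D$ is, up to sign, the quadratic form $\det B$ on covectors $(B,B')$, and the invariant metric is $\operatorname{tr}B^2+\operatorname{tr}B'^2$. The nonzero eigenvalues of the symbol are $\frac12,-\frac12,-\frac12$. Their sum is nonzero, and averaging over the stabilizer does not change it.

Thus $u$ is a smooth, nonnegative harmonic function on $\mathcal A_2$, and it is positive by the maximum principle. For a compactly supported Lipschitz function $\varphi$, integration by parts gives
$$\int\varphi^2|\nabla\log u|^2d\mu\le4\int|\nabla\varphi|^2d\mu .$$
Since $\mathcal A_2$ is complete and has finite volume, we can let $\varphi$ increase to $1$ while the right side tends to $0$. So $u$ is constant, which proves the first assertion of Theorem 1.

### 5.3. Completion of the proof of Theorem 1

We pass from mass to zeros by the argument of Shiffman and Zelditch [20] and Rudnick [19]. Put
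$$v_F=\frac1k\log\big(\|F\|^{-2}|F|^2(\det Y)^k\big).$$
The mean value inequality on polydiscs of radius $1/k$ gives $v_F\le C(\log k)/k$ on each compact set. Also $v_F-\log\det Y$ is plurisubharmonic.

Equidistribution of mass prevents $v_F$ from tending to $-\infty$ locally uniformly. So every sequence has a subsequence converging in $L^1_{\rm loc}$ to an upper semicontinuous function $v\le0$, with $v-\log\det Y$ plurisubharmonic. If $v$ were negative somewhere, Hartogs' lemma would give a ball whose mass is exponentially small along the subsequence. This is impossible, so $v_F\to0$ in $L^1_{\rm loc}$.

Finally, the Poincaré–Lelong formula reads
$$\frac1k[\operatorname{div}F]=\frac i{2\pi}\partial\bar\partial v_F-\frac i{2\pi}\partial\bar\partial\log\det Y ,$$
and the second assertion follows. ∎
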